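\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\q}{\mathfrak q}
\newcommand{\qb}{\bar{\mathfrak q}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Homology cylinders and the failure of Harer stability]
{Homology cylinders, finite nilpotent covers and the failure of Harer stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

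\begin{abstract}
We prove that the homology of the group $\HH_{g,1}$ of homology cobordism
classes of homology cylinders does not stabilize with the genus in any positive
degree. For all $g,k\ge 1$ the cokernel of $H_k(\HH_{g-1,1})\to H_k(\HH_{g,1})$
is infinitely generated, it has infinite rank if $k\le 2g-1$, and the new
classes survive every further stabilization. In particular $H_2(\HH_{g,1})$ has
infinite rank for $g\ge2$, which answers a question of Morita. We also prove
that $\HH_{g,1}$ is not generated by the cylinders supported in complements of
essential curves. The main tool is the torsion of a finite nilpotent cover,
split according to the eigenvalues of a central deck transformation. All
results hold in both the smooth and the topological category.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A brief summary}
The mapping class group $\Gamma_{g,1}$ of a surface of genus $g$ with one
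boundary component has three familiar properties:
\begin{itemize}
\item[(a)] in each degree, its homology is independent of $g$ once $g$ is large;
\item[(b)] for large $g$, its second homology has rank one and is detected by
the signature of surface bundles;
\item[(c)] it is generated by elements supported on proper subsurfaces.
\end{itemize}
It is a subgroup of the group $\HH_{g,1}$ of homology cobordism classes of
\emph{homology cylinders}, to which the symplectic representation, the
signature cocycle and the Johnson homomorphisms all extend. We will see that
$\HH_{g,1}$ has none of the three properties.

Property (a) fails in every positive degree and at every genus, see Theorem
\ref{thm.main}. The second homology has infinite rank when $g\ge 2$, see
Corollary \ref{cor.main}, and (c) fails even after abelianization, see Theorem
\ref{thm.frag}. The statements about rank remain true in the quotient of
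$\HH_{g,1}$ that is seen by the symplectic representation and the Johnson
homomorphisms, see Theorem \ref{thm.nil}.

One observation lies behind all of this. Homology cylinders act on
characteristic finite nilpotent quotients $P$ of the surface group, and they fix
the class $z$ of the boundary. We choose $P$ so that $z$ is central of order
$3$. The torsion in the homology of the $P$-cover of a cylinder then splits
according to the eigenvalues of $z$, and the discrepancy between the two
non-real eigenvalues is additive and invariant under homology cobordism. If the
cylinder comes from a surface of smaller genus, then $z$ freely permutes the
components of the cover of that surface, and there is no discrepancy.

\subsection{History}
Properties (b) and (a) are theorems of Harer \cite{Ha1,Ha2}, and the stable
rational homology was computed by Madsen and Weiss \cite{MW}. Property (c) is
the Dehn--Lickorish theorem. Church and Putman \cite{CP} proved a version of it
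for each term of the Johnson filtration.

Homology cylinders are due to Goussarov and Habiro \cite{Go,Hb}, and the group
$\HH_{g,1}$ to Garoufalidis and Levine \cite{GL,Le3}. Morita
\cite[Problem 11.4]{Mo} asked for its first two homology groups, and in
particular whether the second has rank one, given by the signature. Cha, Friedl
and Kim \cite{CFK} took up the general question of which properties of
$\Gamma_{g,1}$ carry over. Using the torsion of the universal abelian cover,
first studied by Sakasai \cite{Sa2}, they found a split epimorphism
$\HH_{g,1}\to(\Z/2)^\infty$ for $g\geq 1$. This makes the homology infinitely
generated in every positive degree, but it gives no information on the rank or
on the effect of raising the genus. They also obtained homomorphisms onto $\Z$,
but only for surfaces with at least two boundary components. For one boundary
component, Massuyeau and Sakasai \cite{MS} proved that
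$H_1(\HH_{g,1};\Q)\ne0$ by means of a finite type invariant. As far as we know,
(a) was undecided for $\HH_{g,1}$ in every positive degree, and so was (b).

Several of our ingredients are known. The duality argument, and the device of
comparing a prime with its conjugate, are those of \cite{CFK}. That covers with
a $p$-group of deck transformations behave well under homology equivalences was
exploited by Levine \cite{Le2}, and for homology cylinders by Song \cite{So}.
The way we alter a surgery curve goes back to Levine's realization of Alexander
polynomials \cite{Le1}. Abelian cycles are a standard means of detecting
cohomology of the Torelli group, see for instance \cite{Sa1}. What we add is a
family of coefficient systems that are preserved by every homology cylinder and
differ from their complex conjugates, but become real on prescribed
subsurfaces.

\section{Statement of the results}

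\subsection{Conventions}
Manifolds are compact, connected and oriented, and surfaces have non-empty
boundary unless we call them closed. Homology has integer coefficients unless
others are shown. The lower central series of a group $G$ is written
$\gamma_nG$, with $\gamma_1G=G$. We put $[x,y]=xyx^{-1}y^{-1}$ in a group and
$[X,Y]=XY-YX$ in an algebra.

Let $\zeta=e^{2\pi i/3}$ and $R=\Z[\zeta]$. By a \emph{prime} $\q$ we mean a
non-zero prime ideal of $R$ that does not contain $3$, and $v_\q$ is its
valuation. A prime is \emph{split} if $\q\ne\qb$. Otherwise it is \emph{inert},
and is generated by a prime number $q\equiv2\pmod 3$.

We fix surfaces $\Sigma_{0,1}\subset\Sigma_{1,1}\subset\cdots$, each in the
interior of the next, where $\Sigma_{g,1}$ has genus $g$ and one boundary
component. Their fundamental groups are free on compatible standard bases
$x_1,y_1,\dots,x_g,y_g$, and the boundary of $\Sigma_{g,1}$ represents
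$\omega_g=[x_1,y_1]\cdots[x_g,y_g]$.

\subsection{Homology cylinders and stabilization}
A \emph{homology cylinder} over a surface $S$ is a $3$-manifold $M$ with an
orientation-preserving identification $\partial M\cong\partial(S\times I)$,
such that the inclusions $i^\pm$ of the top and bottom copies $S^\pm$ of $S$ are
homology equivalences. The product $MN$ is formed by placing $M$ on top of $N$.
Two cylinders $M,N$ are \emph{homology cobordant} if $M\cup_\partial(-N)$ bounds
a $4$-manifold $W$ with $H_*(W,M)=H_*(W,N)=0$. The equivalence classes form a
group $\HH(S)$, see \cite{GL,Le3,CFK}, and we write
$\HH_{g,1}=\HH(\Sigma_{g,1})$. One may take $W$ to be smooth or topological;
everything below applies to both groups.

If $S$ lies in the interior of a surface $\Sigma$, then extending by the product
cylinder gives a homomorphism $\HH(S)\to\HH(\Sigma)$. Elements of its image are
said to be \emph{supported on} $S$. Elements with disjoint supports commute. In
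particular we have stabilization maps $\HH_{g-1,1}\to\HH_{g,1}$, and we denote
the direct limit by $\HH_{\infty,1}$. For $1\le g\le r\le\infty$ let
$$
C_k(g,r)=\frac{\im\bigl(H_k(\HH_{g,1})\to H_k(\HH_{r,1})\bigr)}
{\im\bigl(H_k(\HH_{g-1,1})\to H_k(\HH_{r,1})\bigr)} .
$$
This is the part of the homology of $\HH_{r,1}$ that first appears in genus
$g$. For $r=g$ it is the cokernel of stabilization.

\begin{theorem}\label{thm.main}
Let $k\ge1$ and $1\le g\le r\le\infty$.\newline
(i) The vector space $C_k(g,r)\otimes\Z/2$ has infinite dimension.\newline
(ii) If $k\le 2g-1$, then $C_k(g,r)$ has infinite rank.
\end{theorem}

\begin{corollary}\label{cor.main}
For $g,k\ge1$ the map $H_k(\HH_{g-1,1})\to H_k(\HH_{g,1})$ is never onto. With
rational coefficients it fails to be onto whenever $g\ge(k+1)/2$. For every
$g\ge2$ the group $H_2(\HH_{g,1})$ has infinite rank.
\end{corollary}

The last assertion is a negative answer to Morita's question about the rank.

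\subsection{Supports}
A simple closed curve in $\Sigma_{g,1}$ is \emph{essential} if it neither bounds
a disk nor is parallel to the boundary. In degree one we can kill much more
than the image of stabilization.

\begin{theorem}\label{thm.frag}
For every $g\ge1$ there is a homomorphism from $\HH_{g,1}$ onto a free abelian
group of infinite rank which vanishes on every element supported in the
complement of an essential simple closed curve.
\end{theorem}

\subsection{The action on nilpotent quotients}
Let $F=\pi_1\Sigma_{g,1}$. We use the theorem of Stallings \cite{St} in the
following form: a homology equivalence $X\to Y$ of connected complexes induces
isomorphisms $\pi_1X/\gamma_n\pi_1X\cong\pi_1Y/\gamma_n\pi_1Y$ for all $n$. As
in \cite{GL}, it yields homomorphisms
$$
\sigma_n\colon\HH_{g,1}\to\Aut(F/\gamma_nF),\qquad
\sigma_n(M)=(i^+_*)^{-1}i^-_* ,
$$
and each $\sigma_n(M)$ fixes $\omega_g$. Let $\HH_{g,1}[\infty]$ be the
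intersection of their kernels. Stabilization maps $\HH_{g-1,1}[\infty]$ into
$\HH_{g,1}[\infty]$.

\begin{theorem}\label{thm.nil}
Theorem \ref{thm.main}(ii) and Theorem \ref{thm.frag} remain true when each
$\HH_{g,1}$ is replaced by $\HH_{g,1}/\HH_{g,1}[\infty]$.
\end{theorem}

\subsection{The invariants}\label{sub.inv}
Fix $\Sigma=\Sigma_{r,1}$ with $r$ finite, and let $F=\pi_1\Sigma$. Let $A$ be
the ring of power series over $\F_3$ in non-commuting variables
$X_1,Y_1,\dots,X_r,Y_r$, and let $J$ be the ideal generated by the variables.
The Magnus expansion $x_i\mapsto1+X_i$, $y_i\mapsto1+Y_i$ maps $F$ to $1+J$. We
identify $V=H_1(\Sigma;\F_3)$ with the span of the variables, which form a
symplectic basis. The group $\Sp(V)$ is the stabilizer of the tensor
$\Omega_r=\sum_{i\le r}[X_i,Y_i]$.

For $n\ge2$ let $P=P_n$ be the image of $F$ in $A/J^{n+1}$. It is a finite
$3$-group, and we write $p\colon F\to P$ for the projection. Suppose that
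$u\in V^{\otimes n}$ is a non-zero Lie element, that is, a linear combination of
iterated brackets of elements of $V$. Then $1+u$ lies in $p(\gamma_nF)$, and it
is central of order $3$ in $P$. We call a set $U$ of such elements
\emph{admissible of degree} $n$ if it is invariant under $\Sp(V)$. Define right
$R[P]$-modules
$$
E_z=R[P]/(z-\zeta)\quad\text{for } z\in 1+U,
\qquad\qquad E_U=\bigoplus_{z\in1+U}E_z .
$$

If $E$ is a local system of $R$-modules on a pair $(Y,X)$ and $H_*(Y,X;E)$ is
finite, we put
$$
\ell_\q(Y,X;E)=\sum_i(-1)^{i+1}\operatorname{length}_{R_\q}H_i(Y,X;E)_\q .
$$
Let $M$ be a homology cylinder over $\Sigma$. By Lemma \ref{lem.ext} below, $p$
extends uniquely from $\Sigma^-$ to $\pi_1M$, and $H_*(M,\Sigma^-;E_U)$ is
finite. Write $\ell_\q(M)=\ell_\q(M,\Sigma^-;E_U)$ and set
$$
\lambda^U_\q(M)=\ell_\q(M)-\ell_{\qb}(M)\quad(\q\text{ split}),
\qquad\qquad
\epsilon^U_\q(M)=\ell_\q(M)\bmod2\quad(\q\text{ inert}).
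$$
For a given $M$, all but finitely many of these numbers are zero.

\begin{proposition}\label{prop.inv}
Let $U$ be admissible.\newline
(i) $\lambda^U_\q\colon\HH(\Sigma)\to\Z$ and
$\epsilon^U_\q\colon\HH(\Sigma)\to\Z/2$ are well-defined homomorphisms.\newline
(ii) Let $S\subset\Sigma$ be a subsurface and $Q$ the image of $\pi_1S$ in $P$.
If $Q$ contains no element of $1+U$, then $\lambda^U_\q$ vanishes on all
elements supported on $S$.\newline
(iii) $\lambda^U_\q$ vanishes on $\HH_{r,1}[\infty]$.
\end{proposition}

Here $Q$ is defined up to conjugacy, which is harmless since $1+U$ is central.

\begin{remark}
If $U=-U$, then $E_U$ is isomorphic to its complex conjugate and
$\lambda^U_\q=0$. This always happens in odd degree, because $-1\in\Sp(V)$. The
same symmetry prevents abelian covers from giving integer-valued homomorphisms
in this way when the boundary is connected. The first admissible set that
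breaks it is $\{\Omega_r\}$.
\end{remark}

\subsection{Realization}
With $S$ and $Q$ as above, let $\tilde S\to S$ be the connected regular cover
with group $Q$, and let $\hat S$ be the closed surface obtained by capping off
$\tilde S$ with disks. The action of $Q$ extends to $\hat S$.

\begin{proposition}\label{prop.real}
Suppose that $Q$ contains exactly one element $z$ of $1+U$, and that $z$ acts
non-trivially on $H_1(\hat S)$. Then there is an integer $d\ne0$ such that, for
infinitely many split primes $\q$, surgery on some knot in $S\times I$ gives a
homology cylinder $M$ with
$$\lambda^U_\q(M)=d\,[P:Q].$$
If $Q\cong(\Z/3)^2$ and $\hat S$ is a torus, we may take $d=1$. The knots lift
to $\tilde S\times I$, and the choice of $d$, of the primes and of the knots
depends only on $S$, the homomorphism $\pi_1S\to Q$ and the element $z$.
\end{proposition}

\subsection{Plan of the proof}
Section \ref{sec.tor} is algebraic topology, and establishes Proposition
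\ref{prop.inv}. In Section \ref{sec.real} we compute the invariants of a surgery
from linking numbers in the cover, and obtain Proposition \ref{prop.real}.

The theorems are proved in Section \ref{sec.proofs}. For Theorem \ref{thm.main}
we take admissible sets of degree $2$, and evaluate cup products of our
invariants on cylinders with disjoint supports. For Theorem \ref{thm.frag} we
take a single invariant tensor of degree $6$. Section \ref{sec.que} records what
we leave open.

\section{Torsion in finite covers}\label{sec.tor}

In this section $E$ denotes a right $R[P]$-module that is free of finite rank
over $R$.

\begin{lemma}\label{lem.ext}
Let $X\subset Y$ be an inclusion of manifolds with $H_*(Y,X)=0$. Every
homomorphism $\pi_1X\to P$ extends uniquely to $\pi_1Y$, and the extension has
the same image. Moreover $H_*(Y,X;E)$ is finite.
\end{lemma}

\begin{proof}
The first statement follows from the theorem of Stallings, since $P$ is
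nilpotent. As $P$ is a $3$-group, $E/3E$ has a finite filtration whose quotients
are trivial $\F_3[P]$-modules. Hence $H_*(Y,X;E/3E)=0$. So multiplication by $3$
is bijective on the finitely generated abelian group $H_*(Y,X;E)$, which is
therefore finite.
\end{proof}

\begin{lemma}\label{lem.dual}
Let $Y$ be an $m$-manifold with a homomorphism $\pi_1Y\to P$. Suppose that
$\partial Y$ is the union of two submanifolds $X,X'$ meeting in their common
boundary, and that $H_*(Y,X)=H_*(Y,X')=0$. Then
$$\ell_\q(Y,X';E_U)=(-1)^{m-1}\ell_{\qb}(Y,X;E_U).$$
\end{lemma}

\begin{proof}
In a basis of coset representatives, $P$ acts on $E_U$ by monomial matrices
whose non-zero entries are powers of $\zeta$. These matrices are unitary, so the
dual of $E_U$ is its complex conjugate $\bar E_U$. The ring $R$ is a principal
ideal domain and the homology groups involved are finite. Poincar\'e duality
and universal coefficients therefore give
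$$
H_i(Y,X';E_U)\cong H^{m-i}(Y,X;E_U)\cong
\operatorname{Ext}^1_R\bigl(H_{m-i-1}(Y,X;\bar E_U),R\bigr).
$$
The length of the last module at $\q$ is that of $H_{m-i-1}(Y,X;\bar E_U)$ at
$\q$, which is that of $H_{m-i-1}(Y,X;E_U)$ at $\qb$. Now take the alternating
sum.
\end{proof}

\begin{proof}(of Proposition \ref{prop.inv}(i))
For a cylinder $M$, let $\phi^\pm_M\colon\pi_1M\to P$ be the extension of $p$
from $\Sigma^\pm$. Lift $\sigma_{n+1}(M)$ to an endomorphism $f$ of $F$. It
induces an endomorphism of the algebra $A/J^{n+1}$, and hence an endomorphism
$\alpha_M$ of $P$. Since $\sigma_{n+1}(M)$ is onto, $\alpha_M$ is an
automorphism, and uniqueness of extensions gives $\phi^+_M=\alpha_M\phi^-_M$.

On $J^j/J^{j+1}=V^{\otimes j}$ the map $f$ acts by the tensor power of its
action on $V$. The expansion of $\omega_r$ is $1+\Omega_r$ modulo $J^3$, and $f$
fixes $\omega_r$ modulo $\gamma_3F$. So $f$ acts on $V$ by an element of
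$\Sp(V)$, and $\alpha_M$ permutes $1+U$. Consequently
\begin{equation}\label{eq.inv}
\alpha_M^*E_U\cong E_U .
\end{equation}

The homomorphism $\phi^-_{MN}$ restricts to $\phi^-_N$ on $N$, and to
$\alpha_N^{-1}\phi^-_M$ on $M$. The exact sequence of the triple
$(MN,N,\Sigma^-)$, excision and \eqref{eq.inv} now give
$\ell_\q(MN)=\ell_\q(M)+\ell_\q(N)$.

Next let $W$ be a homology cobordism from $M$ to $N$. The extension of $p$ from
$\Sigma^-$ to $W$ restricts to $\phi^-_M$ and to $\phi^-_N$. Omitting $E_U$ from
the notation, the triples $(W,M,\Sigma^-)$ and $(W,N,\Sigma^-)$ give
$$\ell_\q(M)+\ell_\q(W,M)=\ell_\q(W,\Sigma^-)=\ell_\q(N)+\ell_\q(W,N).$$
By Lemma \ref{lem.dual} with $m=4$, we get
$$\ell_\q(N)-\ell_\q(M)=\ell_\q(W,M)+\ell_{\qb}(W,M).$$
The right-hand side is symmetric in $\q$ and $\qb$, and it is even if $\q=\qb$.
So $\lambda^U_\q$ and $\epsilon^U_\q$ are invariants of homology cobordism.
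\end{proof}

\begin{proof}(of Proposition \ref{prop.inv}(ii))
Let $M$ be the extension of a cylinder $M_S$ over $S$. By Lemma \ref{lem.ext}
the image of $\pi_1M_S$ in $P$ is $Q$, and by excision
\begin{equation}\label{eq.exc}
\ell_\q(M)=\sum_{z\in1+U}\ell_\q(M_S,S^-;E_z|_Q).
\end{equation}
The group ring of $P$ is free over that of any subgroup. We apply this to $Q$
when $z\in Q$, and to $Q\times\langle z\rangle$ when $z\notin Q$, and find
\begin{equation}\label{eq.res}
E_z|_Q\cong
\begin{cases}
\bigl(R[Q]/(z-\zeta)\bigr)^{[P:Q]}&\text{if } z\in Q,\\
R[Q]^{[P:Q]/3}&\text{if } z\notin Q.
\end{cases}
\end{equation}
Homology with coefficients in $R[Q]=R\otimes\Z[Q]$ is the tensor product of $R$
with a finite abelian group, so it has the same length at $\q$ and at $\qb$.
Thus a summand with $z\notin Q$ contributes nothing to $\lambda^U_\q(M)$.
\end{proof}

\begin{proof}(of Proposition \ref{prop.inv}(iii))
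Let $M$ represent an element of $\HH_{r,1}[\infty]$. Then $i^+_*$ and $i^-_*$
agree in every nilpotent quotient of $\pi_1M$. In particular
$\phi^+_M=\phi^-_M$, so $i^\pm$ lift to equivariant maps
$\tilde\Sigma\to\tilde M$ of $P$-covers. For each $j$, the group $\pi_1M$ has a
quotient that is an extension of $P$ by $H_1(\tilde M;\Z/3^j)$, and this
quotient is a finite $3$-group. So the two lifts induce the same map
$H_1(\tilde\Sigma)\to H_1(\tilde M;\Z/3^j)$ for every $j$, and hence the same
map on rational homology. It follows that the two maps
$$i^\pm_*\colon H_1(\Sigma;E_U)\to H_1(M;E_U)$$
agree modulo torsion.

Since $\Sigma$ and $M$ are homotopy equivalent to complexes of dimension $1$ and
$2$, the modules $H_1(\Sigma;E_U)$ and $H_2(M;E_U)$ are torsion-free. The
relative groups are finite, so $i^\pm_*$ are injective and $H_2(M;E_U)=0$. Both
inclusions are isomorphisms on $H_0$. Thus $H_*(M,\Sigma^\pm;E_U)$ is the
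cokernel of $i^\pm_*$, placed in degree $1$. Its length is the length of the
torsion of $H_1(M;E_U)$ plus the length of the cokernel modulo torsion, and this
is the same for both signs. By Lemma \ref{lem.dual} with $m=3$,
$$\ell_\q(M)=\ell_\q(M,\Sigma^+;E_U)=\ell_{\qb}(M).$$
Hence $\lambda^U_\q(M)=0$.
\end{proof}

\section{Realization by surgery}\label{sec.real}

\subsection{Linking numbers in the cover}
Fix a surface $S$ and a homomorphism of $\pi_1S$ onto a finite $3$-group $Q$,
which acts on the left of the cover $\tilde S$. For disjoint oriented knots
$c,c'$ in a thickened surface, let $\lk(c,c')$ be the signed number of crossings
at which $c$ passes over $c'$. Equivalently, it is the intersection number of
$c'$ with the vertical annulus that joins $c$ to the bottom surface. As in
\cite{GL}, this pairing is not symmetric:
\begin{equation}\label{eq.lk}
\lk(c,c')-\lk(c',c)=c\cdot c',
\end{equation}
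where the dot is the intersection number of the projections.

Let $\kappa\subset S\times I$ be a knot whose class in $Q$ is trivial. Give it
the framing whose parallel $\kappa'$ satisfies $\lk(\kappa',\kappa)=1$, and let
$M_\kappa$ be the result of surgery. Choose a lift $\tilde\kappa$, with parallel
$\tilde\kappa'$, and put
$$a(\kappa)=\sum_{w\in Q}\lk(\tilde\kappa',w\tilde\kappa)\,w\ \in\ \Z[Q].$$
The sum of the coefficients is $1$. Let $v\in H_1(\hat S)$ be the class of
$\tilde\kappa$, and let a bar denote the involution $w\mapsto w^{-1}$ of
$\Z[Q]$. Since $\lk(\tilde\kappa,w^{-1}\tilde\kappa)=
\lk(w\tilde\kappa,\tilde\kappa)$ for $w\ne 1$, Equation \eqref{eq.lk} gives
\begin{equation}\label{eq.skew}
a(\kappa)-\overline{a(\kappa)}=\sum_{w\in Q}(v\cdot wv)\,w .
\end{equation}

\begin{lemma}\label{lem.surg}
The manifold $M_\kappa$ is a homology cylinder over $S$. For every right
$R[Q]$-module $E$ that is free of finite rank over $R$, the determinant of
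$a(\kappa)$ on $E$ is non-zero, and
$$\ell_\q(M_\kappa,S^-;E)=v_\q\bigl(\det(a(\kappa)\mid E)\bigr).$$
\end{lemma}

\begin{proof}
Let $N$ be a tubular neighborhood of $\kappa$, and $X$ its exterior. The
homomorphism to $Q$ is trivial on $\pi_1\partial N$, so it extends from $X$ to
$M_\kappa$. Since $H_*(S\times I,S^-;E)=0$, excision gives
$H_i(X,S^-;E)\cong H_{i+1}(N,\partial N;E)$. This is a copy of $E$ for $i=1$,
carried by a meridian $\tilde\mu$ of $\tilde\kappa$. It is a copy of $E$ for
$i=2$, carried by the boundary torus. It is zero otherwise.

We obtain $M_\kappa$ from $X$ by attaching a $2$-cell along $\kappa'$ and then a
$3$-cell. The $3$-cell cancels the boundary torus. The vertical annulus below
$\tilde\kappa'$ shows that $\tilde\kappa'$ is homologous to
$a(\kappa)\tilde\mu$, relative to the bottom surface. Hence $H_*(M_\kappa,S^-;E)$
is the homology of the complex $E\to E$, $e\mapsto e\,a(\kappa)$, placed in
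degrees $2$ and $1$.

With trivial coefficients $\Z$ the same computation gives the identity map. So
$H_*(M_\kappa,S^-)=0$, and $H_*(M_\kappa,S^+)=0$ by duality. For general $E$ the
homology is finite by Lemma \ref{lem.ext}. So the map is injective, and the
length of its cokernel is the valuation of its determinant.
\end{proof}

In particular the integer $\delta(\kappa)=\det(a(\kappa)\mid\Z[Q])$ is not zero.
If $\q$ does not divide it, then $a(\kappa)$ is invertible in $R_\q[Q]$ and in
$R_{\qb}[Q]$. Therefore
\begin{equation}\label{eq.good}
\ell_\q(M_\kappa,S^-;E)=\ell_{\qb}(M_\kappa,S^-;E)=0
\quad\text{for all } E,\text{ if }\q\nmid\delta(\kappa).
\end{equation}

\begin{lemma}\label{lem.finger}
Let $z\in Q$ have order $3$. For every $m\in\Z$ there is a knot $\kappa_m$,
homotopic to $\kappa$, with
$$a(\kappa_m)=a(\kappa)+m(2-z-z^{-1}).$$
\end{lemma}

\begin{proof}
Drag a short arc of $\kappa$ along a loop that represents $z$, and pass it once
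through $\kappa$. This crossing change can be given either sign $\eta$. In the
cover, $\tilde\kappa$ passes once through $z\tilde\kappa$, once through
$z^{-1}\tilde\kappa$, and through no other lift. So the coefficients of $z$ and
$z^{-1}$ both change by $\eta$. The framing is chosen so that the coefficients
sum to $1$, so the coefficient of the identity changes by $-2\eta$. Repeat this
$|m|$ times.
\end{proof}

\subsection{The choice of primes}

\begin{lemma}\label{lem.primes}
Let $f\in R[T]$ be monic. Suppose that a monic irreducible polynomial
$\varphi\in\Q(\zeta)[T]$ has multiplicity $e>0$ in $f$ and multiplicity $e'$ in
the conjugate polynomial $\bar f$. Then for infinitely many split primes $\q$
there is $m\in\Z$ with
$$v_\q(f(3m))-v_{\qb}(f(3m))=e-e'.$$
\end{lemma}

\begin{proof}
The monic irreducible factors of $f\bar f$ lie in $R[T]$. Let $L$ be a number
field containing $\zeta$ and all their roots. Infinitely many prime numbers $q$
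split completely in $L$. Let $\q$ be a prime of $R$ above such a $q$. Then $\q$
is split and $R/\q^2=\Z/q^2$. For all but finitely many of these $q$, the
polynomial $\varphi$ has a simple root $t\in\Z$ modulo $\q$ which is not a root
of any other irreducible factor of $f\bar f$. Replacing $t$ by $t+q$ if
necessary, we have $v_\q(\varphi(t))=1$. Adding a multiple of $q^2$, we may
assume that $t=3m$. Then $v_\q(f(t))=e$, and
$v_{\qb}(f(t))=v_\q(\bar f(t))=e'$.
\end{proof}

\begin{proof}(of Proposition \ref{prop.real})
There is a class $v\in H_1(\hat S)$ with $v\cdot zv\ne0$. Otherwise polarization
would give $v\cdot(z-z^{-1})v'=0$ for all $v,v'$. Then $z^2$ would act
trivially, and so would $z=z^4$. Every class in $H_1(\hat S)$ is represented by a
loop in $\tilde S$, so we can choose a knot $\kappa\subset S\times I$ with a
lift in the class $v$.

Write $a(\kappa)=a=\sum a_ww$, and let
$$f(T)=\det\bigl(T+a\mid R[Q]/(z-\zeta)\bigr).$$
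An element of $Q$ outside $\langle z\rangle$ fixes no coset of
$\langle z\rangle$, so it has trace zero on this module. The trace of $a$ is
therefore
$$\tfrac13|Q|\,\bigl(a_1+a_z\zeta+a_{z^{-1}}\bar\zeta\bigr).$$
By \eqref{eq.skew} we have $a_z-a_{z^{-1}}=v\cdot zv\ne0$. So the trace is not
real, and $f\ne\bar f$. Choose an irreducible factor $\varphi$ of $f$ for which
$d=e-e'$ is positive.

Let $\kappa_m$ be the knots of Lemma \ref{lem.finger}. The element
$2-z-z^{-1}$ acts on $R[Q]/(z-\zeta)$ as the scalar $3$. The elements of $1+U$
other than $z$ lie outside $Q$, and do not contribute to $\lambda^U_\q$. So
\eqref{eq.exc}, \eqref{eq.res} and Lemma \ref{lem.surg} give
$$\lambda^U_\q(M_{\kappa_m})=[P:Q]\,\bigl(v_\q(f(3m))-v_{\qb}(f(3m))\bigr).$$
The first assertion now follows from Lemma \ref{lem.primes}. None of our choices
involved $P$ or $U$, which proves the last assertion.

Suppose finally that $Q\cong(\Z/3)^2$ and that $\hat S$ is a torus. Then
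$f=\prod_\chi(T+\chi(a))$, where $\chi$ runs over the three characters of $Q$
with $\chi(z)=\zeta$. The element $z$ has eigenvalues $\zeta$ and $\bar\zeta$ on
$H_1(\hat S;\mathbb C)$. So $Q$ acts on the two eigenlines by characters
$\chi_0$ and $\bar\chi_0$, with $\chi_0(z)=\zeta$. By \eqref{eq.skew},
$$\chi(a)-\overline{\chi(a)}=v\cdot\sum_{w\in Q}\chi(w)\,wv .$$
The sum is a multiple of the projection of $v$ to the $\bar\chi$-eigenspace, so
it vanishes for the two characters $\chi\ne\chi_0$ in our product. Hence $f$ has
two real roots. The third is not real, because $f\ne\bar f$. The factor
$\varphi=T+\chi_0(a)$ thus gives $d=1$.
\end{proof}

To verify the hypothesis on $z$ we will use the Lefschetz formula. A non-trivial
element $z\in Q$ has finitely many fixed points on $\hat S$, each of index $+1$.
Therefore
\begin{equation}\label{eq.lef}
\text{if $z$ acts trivially on $H_1(\hat S)$, then }
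|\operatorname{Fix}(z)|=\chi(\hat S).
\end{equation}

\section{Unstable homology classes}\label{sec.proofs}

\subsection{Pairs of pants and annuli}\label{sub.pants}
Fix $1\le g\le r<\infty$ and take $n=2$. The group $P$ then has exponent $3$.
For a non-degenerate subspace $W\subset V$ with symplectic basis $X'_i,Y'_i$,
the tensor $\Omega_W=\sum[X'_i,Y'_i]$ does not depend on the basis. For
$1\le h\le r$ the set
$$U_h=\{\Omega_W\mid \dim W=2h\}$$
is admissible. We recover $W$ from $\Omega_W$ as its \emph{support}, the
smallest subspace whose tensor square contains it. In particular
$-\Omega_W\notin U_h$.

The image of $\pi_1\Sigma_{g-1,1}$ in $P$ involves only the first $2g-2$
variables, so it contains no element of $1+U_g$. By Proposition
\ref{prop.inv}(ii),
\begin{equation}\label{eq.van}
\lambda^{U_g}_\q\text{ vanishes on the image of }\HH_{g-1,1}\to\HH_{r,1}.
\end{equation}

Let $T_i$ be the subsurface of genus one that carries $x_i$ and $y_i$, where
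$T_1=\Sigma_{1,1}$ and $T_i\subset\Sigma_{i,1}\setminus\Sigma_{i-1,1}$ for
$i\ge2$. We cut $\Sigma_{g,1}$ into $2g-1$ pairs of pants, and give each a
\emph{level}:
\begin{itemize}
\item for $1\le i\le g$, the surface $T_i$ cut along the curve $x_i$, of level
$1$;
\item for $2\le i\le g$, the part of $\Sigma_{i,1}$ outside
$\Sigma_{i-1,1}\cup T_i$, of level $i$.
\end{itemize}
The pair of pants adjacent to $\partial\Sigma_{g,1}$ has level $g$, and we call
it the \emph{outer} one. We shrink all of them slightly. They are then disjoint
from one another and from a collar of $\partial\Sigma_{g,1}$.

\begin{lemma}\label{lem.pants}
Let $S$ be one of these pairs of pants, of level $h$. For infinitely many split
primes $\q$ there is a cylinder $M_\kappa$ over $S$ such that
$\lambda^{U_h}_\q(M_\kappa)$ is odd for every finite $r\ge g$.
\end{lemma}

\begin{proof}
If $S\subset T_i$, then $Q$ is generated by $p(x_i)$ and
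$z=p([x_i,y_i])=1+[X_i,Y_i]$. The non-trivial elements of $Q$ in $1+J^2$ are
$1\pm[X_i,Y_i]$, and only $z$ lies in $1+U_1$. For the other pants,
$$Q=\{1+s\,\Omega_{i-1}+t\,[X_i,Y_i]\mid s,t\in\F_3\}.$$
These tensors are supported in the span of the first $2i$ variables. So the only
element of $1+U_i$ in $Q$ is $z=1+\Omega_i=p(\omega_i)$.

In both cases $Q\cong(\Z/3)^2$, and each boundary curve of $S$ has order $3$ in
$Q$. So $\tilde S$ has Euler characteristic $-9$ and nine boundary components,
and $\hat S$ is a torus. The element $z$ is the class of a boundary curve, so it
fixes the center of a capping disk. By \eqref{eq.lef} it acts non-trivially on
$H_1(\hat S)$. Proposition \ref{prop.real} thus applies with $d=1$. The index
$[P:Q]$ is a power of $3$, and neither $\pi_1S\to Q$ nor $z$ depends on $r$.
\end{proof}

\begin{lemma}\label{lem.ann}
Let $S$ be an annulus parallel to $\partial\Sigma_{g,1}$, and let $\q=(q)$ be an
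inert prime. There is a cylinder $M_\kappa$ over $S$ such that
$\epsilon^{U_g}_\q(M_\kappa)=1$ for every finite $r\ge g$.
\end{lemma}

\begin{proof}
Here $Q$ is generated by $z=1+\Omega_g$, which is its only element in $1+U_g$.
Since $q\equiv 2\pmod 3$, we can write $-q=1+3m$. Lemma \ref{lem.finger},
applied to a small unknot, gives a knot with $a(\kappa)=1+m(2-z-z^{-1})$. This
element acts on $R[Q]/(z-\zeta)=R$ as $-q$, and it has determinant $q^2$ on
$R[Q]$. By \eqref{eq.exc}, \eqref{eq.res} and Lemma \ref{lem.surg}, we have
$\ell_\q(M_\kappa)\equiv[P:Q]\equiv1\pmod2$.
\end{proof}

\subsection{Abelian cycles}
Commuting elements $M_1,\dots,M_k$ of a group $G$ define a homomorphism
$\Z^k\to G$. We write $\{M_1,\dots,M_k\}\in H_k(G)$ for the image of the
fundamental class. Let $\psi_1,\dots,\psi_k$ be homomorphisms from $G$ to $\Z$,
or from $G$ to $\Z/2$, regarded as cohomology classes of degree one. Pulling
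back to the $k$-torus gives
\begin{equation}\label{eq.det}
\bigl\langle\psi_1\smallsmile\cdots\smallsmile\psi_k,\ \{M_1,\dots,M_k\}\bigr\rangle
=\pm\det\bigl(\psi_i(M_j)\bigr).
\end{equation}

\begin{proof}(of Theorem \ref{thm.main})
We treat both parts together. For (ii), let $S_1,\dots,S_{k-1}$ be distinct
pairs of pants from Section \ref{sub.pants}, none of them the outer one. This is
possible since $k-1\le2g-2$. For (i), let $S_1,\dots,S_{k-1}$ be disjoint
parallel annuli in the collar of $\partial\Sigma_{g,1}$. In both cases let $S_j$
be the outer pair of pants for every $j\ge k$.

For $j=1,2,\dots$ in turn, choose a prime $\q_j$ and a cylinder
$M_j=M_{\kappa_j}$ over $S_j$ as in Lemma \ref{lem.pants} or Lemma
\ref{lem.ann}. Infinitely many primes are available at each step, so we can
require that $\q_j$ divide none of $\delta(\kappa_1),\dots,\delta(\kappa_{j-1})$.
These choices do not depend on $r$. For $j\ge k$ the cylinders
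$M_1,\dots,M_{k-1},M_j$ have disjoint supports, so they define a class
$$c_j=\{M_1,\dots,M_{k-1},M_j\}\in H_k(\HH_{g,1}).$$

Suppose first that $r$ is finite. Define homomorphisms on $\HH_{r,1}$ by
$\psi_j=\lambda^{U_h}_{\q_j}$ if $S_j$ is a pair of pants of level $h$, and
$\psi_j=\epsilon^{U_g}_{\q_j}$ if $S_j$ is an annulus. In case (i) we reduce all
of them modulo $2$. By construction $\psi_j(M_j)$ is odd, and by \eqref{eq.good}
we have $\psi_i(M_j)=0$ for $i>j$. For $i\ge k$ let
$$\beta_i=\psi_1\smallsmile\cdots\smallsmile\psi_{k-1}\smallsmile\psi_i .$$
The matrix in \eqref{eq.det} is triangular. So for $i,j\ge k$ the value of
$\beta_i$ on the image of $c_j$ is
$$\pm\,\psi_i(M_j)\prod_{l<k}\psi_l(M_l).$$
This is odd if $i=j$, and zero if $i>j$. The outer pair of pants has level $g$,
so by \eqref{eq.van} each $\beta_i$ pulls back to zero on $\HH_{g-1,1}$. Hence
$\beta_i$ defines a homomorphism on $C_k(g,r)$, with values in $\Z$ in case (ii)
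and in $\Z/2$ in case (i).

Consider a non-trivial finite linear combination of the $c_j$, with coefficients
in $\Z$ or in $\Z/2$ respectively. If $i$ is the largest index with a non-zero
coefficient, then $\beta_i$ does not vanish on the combination. So the $c_j$ are
linearly independent in $C_k(g,r)$ in case (ii), and in $C_k(g,r)\otimes\Z/2$ in
case (i).

Finally, homology commutes with direct limits. A relation among the $c_j$ in
$C_k(g,\infty)$, or in $C_k(g,\infty)\otimes\Z/2$, would therefore already hold
for some finite $r$. This settles the case $r=\infty$.
\end{proof}

Corollary \ref{cor.main} is the case $r=g$.

\subsection{An invariant tensor of degree six}

\begin{proof}(of Theorem \ref{thm.frag})
Take $r=g$ and $n=6$, write $\Omega=\Omega_g$, and let
$$u=\sum_{i=1}^g\bigl[[\Omega,X_i],[\Omega,Y_i]\bigr]\ \in\ V^{\otimes6}.$$
This Lie element is the image of $\Omega$ under the $\Sp(V)$-equivariant map
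$X\otimes Y\mapsto[\Omega,X][\Omega,Y]$, so it is fixed by $\Sp(V)$.

Let $D$ be the derivation of $A$ that sends $Y_1$ to $X_1^2$ and kills the other
variables. Then $D\Omega=0$, so
$$Du=\bigl[[\Omega,X_1],[\Omega,X_1^2]\bigr].$$
We claim that $Du\ne0$. Set the variables of index greater than one equal to
zero, and order monomials lexicographically with $Y_1>X_1$. The leading
monomials of $[\Omega,X_1]$ and $[\Omega,X_1^2]$ are $Y_1X_1^2$ and $Y_1X_1^3$.
The two products of these elements thus have different leading monomials, which
proves the claim. In particular $u\ne0$, and $U=\{u\}$ is admissible. Put
$z=1+u$.

Let $S$ be a subsurface disjoint from an essential curve. We show that $z$ is
not in the image of $\pi_1S$. If the curve separates, then both of its sides
have positive genus, so in any case $S$ is disjoint from a non-separating curve.
Diffeomorphisms act transitively on such curves, and they fix $z$. So we may
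assume that $\pi_1S$ lies in the subgroup
$$F'=\langle x_1,\ y_1x_1y_1^{-1},\ x_2,y_2,\dots,x_g,y_g\rangle .$$
Let $\theta$ be the continuous endomorphism of $A$ that sends $1+Y_1$ to
$(1+Y_1)(1+X_1^2)$ and fixes the other variables. Since $1+X_1^2$ commutes with
$1+X_1$, the map $\theta$ fixes the expansion of every element of $F'$. On the
other hand $\theta(b)\equiv b+Db\pmod{J^{j+2}}$ for $b\in J^j$. So a series
$b\equiv1+u\pmod{J^7}$ satisfies
$$\theta(b)-b\equiv Du\not\equiv0\pmod{J^8}.$$
Hence $z\notin p(F')$. By Proposition \ref{prop.inv}(ii), every $\lambda^U_\q$
vanishes on the elements supported on $S$.

Now let $S$ be the complement of an open collar of $\partial\Sigma_{g,1}$, so
that $Q=P$. The order $e$ of $p(\omega_g)$ is greater than one, and
$$\chi(\hat S)=|P|\,(1-2g+1/e)<0 .$$
By \eqref{eq.lef}, $z$ acts non-trivially on $H_1(\hat S)$. By Proposition
\ref{prop.real}, infinitely many coordinates of the homomorphism
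$$(\lambda^U_\q)_\q\colon\HH_{g,1}\to\bigoplus_{\q\text{ split}}\Z$$
are non-zero. Its image is therefore not finitely generated. Being a subgroup of
a free abelian group, the image is free abelian of infinite rank.
\end{proof}

\begin{proof}(of Theorem \ref{thm.nil})
The only homomorphisms used for Theorem \ref{thm.main}(ii) and Theorem
\ref{thm.frag} are the $\lambda^U_\q$. By Proposition \ref{prop.inv}(iii) they
descend to the quotient groups. Both proofs then apply without change to the
images of the same cylinders.
\end{proof}

\section{Questions}\label{sec.que}

The bound $2g-1$ in Theorem \ref{thm.main}(ii) is the number of pairs of pants
in a decomposition of $\Sigma_{g,1}$. In higher degrees we detect our cycles
only modulo $2$.

\begin{question}
Does $C_k(g,g)$ have infinite rank for all $g,k\ge1$?
\end{question}

The classes constructed above survive stabilization, but our methods give no
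upper bound on the homology.

\begin{question}
Is $H_k(\HH_{g-1,1})\to H_k(\HH_{g,1})$ injective, at least when $g$ is large
compared with $k$?
\end{question}

The homomorphisms of \cite{MS} factor through a single $\sigma_n$, while
Proposition \ref{prop.inv}(iii) uses all the $\sigma_n$ at once.

\begin{question}
Is the rational abelianization of $\HH_{g,1}/\HH_{g,1}[\infty]$ detected by the
homomorphisms that factor through some $\sigma_n$, together with torsion
invariants of covers whose deck group is a finite $p$-group?
\end{question}

\begin{thebibliography}{CFK}

\bibitem[CFK]{CFK} J. C. Cha, S. Friedl and T. Kim,
\emph{The cobordism group of homology cylinders},
Compos. Math. \textbf{147} (2011) 914--942.

\bibitem[CP]{CP} T. Church and A. Putman,
\emph{Generating the Johnson filtration},
Geom. Topol. \textbf{19} (2015) 2217--2255.

\bibitem[GL]{GL} S. Garoufalidis and J. Levine,
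\emph{Tree-level invariants of three-manifolds, Massey products and the Johnson
homomorphism}, in Graphs and patterns in mathematics and theoretical physics,
Proc. Sympos. Pure Math. \textbf{73} (2005) 173--203.

\bibitem[Go]{Go} M. Goussarov,
\emph{Finite type invariants and $n$-equivalence of $3$-manifolds},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999) 517--522.

\bibitem[Hb]{Hb} K. Habiro,
\emph{Claspers and finite type invariants of links},
Geom. Topol. \textbf{4} (2000) 1--83.

\bibitem[Ha1]{Ha1} J. Harer,
\emph{The second homology group of the mapping class group of an orientable
surface}, Invent. Math. \textbf{72} (1983) 221--239.

\bibitem[Ha2]{Ha2} J. Harer,
\emph{Stability of the homology of the mapping class groups of orientable
surfaces}, Ann. of Math. \textbf{121} (1985) 215--249.

\bibitem[Le1]{Le1} J. Levine,
\emph{A characterization of knot polynomials},
Topology \textbf{4} (1965) 135--141.

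\bibitem[Le2]{Le2} J. Levine,
\emph{Link invariants via the eta invariant},
Comment. Math. Helv. \textbf{69} (1994) 82--119.

\bibitem[Le3]{Le3} J. Levine,
\emph{Homology cylinders: an enlargement of the mapping class group},
Algebr. Geom. Topol. \textbf{1} (2001) 243--270.

\bibitem[MW]{MW} I. Madsen and M. Weiss,
\emph{The stable moduli space of Riemann surfaces: Mumford's conjecture},
Ann. of Math. \textbf{165} (2007) 843--941.

\bibitem[MS]{MS} G. Massuyeau and T. Sakasai,
\emph{Morita's trace maps on the group of homology cobordisms},
J. Topol. Anal. \textbf{12} (2020) 775--818.

\bibitem[Mo]{Mo} S. Morita,
\emph{Cohomological structure of the mapping class group and beyond},
in Problems on mapping class groups and related topics,
Proc. Sympos. Pure Math. \textbf{74} (2006) 329--354.

\bibitem[Sa1]{Sa1} T. Sakasai,
\emph{The Johnson homomorphism and the third rational cohomology group of the
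Torelli group}, Topology Appl. \textbf{148} (2005) 83--111.

\bibitem[Sa2]{Sa2} T. Sakasai,
\emph{The Magnus representation and higher-order Alexander invariants for
homology cobordisms of surfaces},
Algebr. Geom. Topol. \textbf{8} (2008) 803--848.

\bibitem[So]{So} M. Song,
\emph{Invariants and structures of the homology cobordism group of homology
cylinders}, Algebr. Geom. Topol. \textbf{16} (2016) 899--943.

\bibitem[St]{St} J. Stallings,
\emph{Homology and central series of groups},
J. Algebra \textbf{2} (1965) 170--181.

\end{thebibliography}

\end{document}
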